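\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\hSLE}{hSLE}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Conformal Restriction Characterization of SLE and Multiple SLEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the measures on $N$ disjoint simple curves that satisfy conformal restriction with central charge $c\le 1$. For every link pattern, such a measure is a constant times the multiple $\SLE_{\kappa}$ measure, where $\kappa\in(0,4]$ is determined by $c$. Neither a Markov property nor the values of the boundary exponents are assumed. The case $N=1$ answers the uniqueness question of Kontsevich and Suhov for curves joining two boundary points, including the range $c<0$. We also show that, for $c>1$, no nonzero finite measure on single curves satisfies conformal restriction.

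The main step is a general uniqueness theorem: for every $c\le1$, the law of a filled random set is determined by its restriction functional. In particular, the chordal, radial and trichordal generalized restriction measures are determined by their exponents. The proof couples the unknown set with an SLE, as in the two-curve construction of hypergeometric SLE, and then solves a convolution equation in a semigroup of conformal maps.
\end{abstract}

\tableofcontents

\section{Introduction}

A random curve in a critical planar lattice model usually satisfies two kinds of exact identities. The first describes what remains after part of the curve has been explored. Together with conformal invariance, it leads to Schramm's characterization of SLE \cite{Sch00}. The second describes how the law of the curve reacts when the domain is made smaller.

We take the weighted self-avoiding walk of \cite{KL07} as an example. A walk receives a weight that is exponential in its length, multiplied by $\exp(-\frac c2 M)$, where $M$ is the mass of the random walk loops in the domain that meet it. The case $c=0$ is the usual self-avoiding walk, and the case $c=-2$ is the loop-erased walk. If a part $A$ of the domain is removed, the walks that hit $A$ are lost. The weight of every other walk is multiplied by $\exp(\frac c2\Lambda)$, where $\Lambda$ is the mass of the loops that meet both the walk and $A$. The continuum version of this rule, combined with conformal covariance, is called \textit{conformal restriction with central charge $c$}.

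Lawler, Schramm and Werner \cite{LSW03} showed that $\SLE_\kappa$ with $\kappa\in(0,4]$ obeys such a rule, with
\begin{equation}\label{eqn::constants}
c=\frac{(3\kappa-8)(6-\kappa)}{2\kappa}\quad\text{and boundary exponent}\quad h=\frac{6-\kappa}{2\kappa}.
\end{equation}
The map $\kappa\mapsto c$ is a bijection from $(0,4]$ onto $(-\infty,1]$. Kontsevich and Suhov \cite{KS07} turned the rule into an axiom, both for loops and for intervals with endpoints on the boundary, and raised the question of whether the axiom determines the measure.

When $c=0$, the rule gives the probability that the curve avoids $A$, and these probabilities determine its law. When $c\neq0$, the rule only gives the expectation of a weight which depends on the whole curve, and it is not clear that these expectations determine anything. In this article we show that they do, for every $c\le1$. Whenever $c\le 1$, the numbers $\kappa\in(0,4]$ and $h$ are those given by~\eqref{eqn::constants}.

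\subsection{Restriction Functional}

Let $\ov\HH$ be the closure of the upper half-plane in the Riemann sphere. A \textit{chord} is a simple curve that joins two distinct points of $\partial\HH$ and otherwise stays in $\HH$. We write $\Lambda(A,B)$ for the Brownian loop measure of the loops in $\HH$ that meet both $A$ and $B$.

Fix disjoint open arcs $I_1,\ldots,I_n$ of $\partial\HH$. For a compact set $K\subset\ov\HH$ disjoint from these arcs, let $O_j(K)$ be the component of $\HH\setminus K$ adjacent to $I_j$. We call $K$ \textit{admissible} if $O_1(K),\ldots,O_n(K)$ are simply connected and distinct. Let $\nu$ be a measure on admissible sets. Its \textit{restriction functional} is
\begin{equation}\label{eqn::functional}
Z_\nu(\eta)=\int\one_{\{K\cap\eta=\emptyset\}}\exp\Big(\frac c2\Lambda(K,\eta)\Big)\,\nu(dK),
\end{equation}
where $\eta=\eta_1\cup\cdots\cup\eta_n$ is a union of disjoint chords and both endpoints of $\eta_j$ lie in $I_j$.

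\begin{theorem}\label{thm::functional}
Fix $c\le1$. Suppose $\nu$ and $\nu'$ are finite measures on admissible sets with $Z_\nu=Z_{\nu'}$. Then $(O_1(K),\ldots,O_n(K))$ has the same distribution under $\nu$ and under $\nu'$.
\end{theorem}

The theorem assumes no conformal invariance. For $n\ge1$ and distinct boundary points $x_1,\ldots,x_n$, take $I_1,\ldots,I_n$ to be the arcs between them. A \textit{filled set} is a compact connected $K\subset\ov\HH$ such that $K\cap\partial\HH=\{x_1,\ldots,x_n\}$ and every component of $\HH\setminus K$ is adjacent to one of the arcs.

\begin{corollary}\label{cor::filled}
Fix $c\le1$. A finite measure on filled sets is determined by its restriction functional. In particular, for each choice of exponents there is at most one chordal, at most one radial, and at most one trichordal restriction measure with central charge $c$.
\end{corollary}

These three families correspond to $n=2$, $n=1$ and $n=3$. They are the probability measures whose restriction functional is a prescribed product of powers of the derivatives, at the marked points, of the map that uniformizes the complement of $\eta$. In the radial case $K$ also contains a marked interior point. They were introduced for $c=0$ in \cite{LSW03,Wu15,Qia18}; see \cite{Qia21} for general $c$.

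\subsection{Characterization of SLE and Multiple SLEs}

Fix a planar link pattern $\alpha=\{\{a_1,b_1\},\ldots,\{a_N,b_N\}\}$ on $\{1,\ldots,2N\}$, with $a_j<b_j$. For $x=(x_1<\cdots<x_{2N})$, let $X_\alpha(x)$ be the set of collections $\gamma=(\gamma_1,\ldots,\gamma_N)$ of disjoint chords in which $\gamma_j$ joins $x_{a_j}$ to $x_{b_j}$. Let $\mu$ be a measure on $X_\alpha(x)$, and let $U\subset\HH$ be an open set that agrees with $\HH$ near the marked points. We define
\begin{equation}\label{eqn::restricted}
\mu^U(d\gamma)=\one_{\{\gamma\subset U\}}\exp\Big(\frac c2\Lambda(\gamma,\HH\setminus U)\Big)\,\mu(d\gamma),
\end{equation}
where $\gamma\subset U$ means $\gamma\cap\HH\subset U$.

\begin{definition}\label{def::restriction}
Let $\mu_x$ be a measure on $X_\alpha(x)$ for each $x$. We say that $(\mu_x)$ satisfies conformal restriction with central charge $c$ and exponents $h_1,\ldots,h_{2N}\in\R$ if it has the following two properties.
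\begin{itemize}
\item Local finiteness. Every $\gamma\in X_\alpha(x)$ has a neighborhood $V$ in $\ov\HH$ such that $\mu_x[\{\gamma':\gamma'\subset V\}]<\infty$.
\item Covariance. Suppose $U\subset\HH$ is simply connected and agrees with $\HH$ near the marked points, and $\varphi:U\to\HH$ is a conformal bijection with $\varphi(x_1)<\cdots<\varphi(x_{2N})$. Then
\begin{equation}\label{eqn::RES}
\varphi_*\mu_x^U=\prod_{i=1}^{2N}\varphi'(x_i)^{h_i}\times\mu_{\varphi(x)}.
\end{equation}
\end{itemize}
\end{definition}

The known example is the multiple $\SLE_\kappa$ measure $\QQ_x$ of Kozdron and Lawler \cite{KL07}, which we recall in Section~\ref{subsec::pre_sle}. For $N=1$ it is chordal $\SLE_\kappa$ with total mass $(x_2-x_1)^{-2h}$. Our main result is that there is no other example.

\begin{theorem}\label{thm::main}
Fix $c\le1$, $N\ge1$ and a link pattern $\alpha$. Suppose $(\mu_x)$ is not identically zero and satisfies conformal restriction with central charge $c$ and exponents $h_1,\ldots,h_{2N}$. Then $h_i=h$ for all $i$, and there is a constant $C\in(0,\infty)$ such that $\mu_x=C\,\QQ_x$ for all $x$.
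\end{theorem}

We point out three features of this statement.
\begin{itemize}
\item The domain Markov property and the resampling property are conclusions, not hypotheses.
\item The partition function $x\mapsto|\mu_x|$ is not assumed to be finite, or even measurable. For $N\ge2$, M\"obius covariance would allow an arbitrary function of $2N-3$ cross-ratios. The theorem forces it to be a multiple of the pure partition function associated with $\alpha$.
\item Every chord on a bordered Riemann surface has a simply connected neighborhood. Hence an assignment of measures to all surfaces that satisfies conformal restriction is determined by its value on $\HH$. The case $N=1$ therefore gives uniqueness in the setting of \cite{KS07}, with the conformal anomaly expressed through Brownian loops as in \cite{BD16}.
\end{itemize}

For finite measures on one chord, the assumption $c\le1$ is necessary.

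\begin{proposition}\label{prop::barrier}
Fix $c>1$ and $N=1$. For any exponents, a family of finite measures satisfying conformal restriction with central charge $c$ is identically zero.
\end{proposition}

\smallbreak
\noindent\textbf{Outline and relation to previous works.}
Section~\ref{sec::pre} contains preliminaries. We prove Theorem~\ref{thm::functional} in Section~\ref{sec::functional}, treat one chord in Section~\ref{sec::one}, and complete the proof of Theorem~\ref{thm::main} in Section~\ref{sec::multiple}.

For $c=0$, Corollary~\ref{cor::filled} and the characterization of one chord go back to \cite{LSW03,Wu15,Qia18}. For $c\in(0,1]$, Cai and Gao \cite{CG25} proved uniqueness in the chordal and radial cases. Their proof uses a loop soup of intensity proportional to $c$, so it requires $c>0$. For loops, uniqueness is due to Werner \cite{Wer08} when $c=0$ and to Baverez and Jego \cite{BJ24} for all $c\le1$. To the best of our knowledge, the boundary cases with $c<0$ have remained open, and so has the case $N\ge2$ for every $c$, including $c=0$.

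Our starting point is an idea from Wu's work on hypergeometric SLE \cite[Sections~4.2 and~6]{Wu17}, which builds on \cite{KL07,Dub07}. There, two curves are coupled through a Brownian loop weight, and the total weight is computed by integrating out either curve first. This identifies the marginal law as $\hSLE$ and shows that a cascade of partition functions does not depend on its order. We perform the same computation when the law of one of the two objects is unknown. The marginal law of the other object is still explicit, and we recover the unknown law from it by a deconvolution.

Identifying a restriction measure through moments of Taylor coefficients is an idea of \cite{CP14,BJ24}, where the moments come from the Virasoro algebra. We use no representation theory. The proof of Proposition~\ref{prop::barrier} uses loop-soup clusters in the spirit of \cite{WW13,CG25}.

\section{Preliminaries}\label{sec::pre}

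\subsection{Curves and Domains}

We identify a collection of disjoint chords with its trace, and we equip compact subsets of $\ov\HH$ with the Hausdorff metric. The space $X_\alpha(x)$ is separable, and the events $\{\gamma\subset U\}$ in~\eqref{eqn::restricted} are open. In particular, a locally finite measure is $\sigma$-finite. We call a measure \textit{s-finite} if it is a countable sum of finite measures. Marginals of $\sigma$-finite measures are s-finite, and Tonelli's theorem holds for s-finite measures.

Suppose $U\subset\HH$ is simply connected and agrees with $\HH$ near two boundary points $u,v$. Let $r_U(u,v)$ be the ratio of the boundary Poisson kernels of $U$ and of $\HH$ at $(u,v)$. Equivalently, $r_U(u,v)=\varphi'(u)\varphi'(v)$ for any conformal bijection $\varphi:U\to\HH$ fixing $u$ and $v$. This is the probability that a Brownian excursion from $u$ to $v$ stays in $U$ \cite[Section~4]{LSW03}. Thus $r_U\in(0,1]$, it is increasing in $U$, and it is less than $1$ if $\HH\setminus U$ has interior points.

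If $\eta_j$ is a chord with both endpoints in $I_j$, we write $D(\eta_j)$ for the Jordan domain bounded by $\eta_j$ and a subarc of $I_j$. For $\eta$ as in~\eqref{eqn::functional}, we set $U(\eta)=\HH\setminus\bigcup_j\ov{D(\eta_j)}$.

\subsection{Brownian Loop Measure}

We use the Brownian loop measure of \cite{LW04}. For an open set $U\subset\HH$, let $\Lambda_U(A,B)$ be the mass of the loops in $U$ that meet $A$ and $B$, so that $\Lambda=\Lambda_\HH$. This quantity is conformally invariant. The loops in $\HH$ with spherical diameter at least $\delta>0$ have finite mass. For open sets $U'\subset U\subset\HH$ and $A\subset U'$, we have
\begin{equation}\label{eqn::cocycle}
\Lambda(A,\HH\setminus U')=\Lambda(A,\HH\setminus U)+\Lambda_U(A,U\setminus U').
\end{equation}
For disjoint chords $\eta=(\eta_1,\ldots,\eta_n)$ and a loop $\ell$, let $N_\eta(\ell)$ be the number of chords that $\ell$ meets. We denote by $m(\eta)<\infty$ the integral of $(N_\eta-1)^+$ against the loop measure in $\HH$.

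\subsection{SLE and Boundary Perturbation}\label{subsec::pre_sle}

Fix $\kappa\in(0,4]$. Let $\PP^U_{u,v}$ be the law of $\SLE_\kappa$ in $U$ from $u$ to $v$, and write $\PP_{u,v}$ when $U=\HH$. Under $\PP_{u,v}$ the curve is almost surely a chord. We use the following two known facts. Some references use a loop measure that is half of ours, and then write $c$ in place of $c/2$.

\begin{lemma}[{\cite[Section~5]{LSW03}, \cite{LW04,Law09}}]\label{lem::perturbation}
Suppose $U\subset\HH$ is simply connected and agrees with $\HH$ near $u$ and $v$. Then
\[
r_U(u,v)^h\,\PP^U_{u,v}(d\eta)=\one_{\{\eta\subset U\}}\exp\Big(\frac c2\Lambda(\eta,\HH\setminus U)\Big)\,\PP_{u,v}(d\eta).
\]
\end{lemma}

For $\rho>-2$, the $\SLE_\kappa(\rho)$ from $0$ to $\infty$ with force point $0_-$ or $0_+$ has driving function
\begin{equation}\label{eqn::sde}
W_t=\sqrt\kappa B_t+\rho\int_0^t\frac{ds}{W_s-V_s},
\end{equation}
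where $V_t$ is the evolution of the force point under the Loewner flow. It is a simple transient curve \cite{MS16a}.

\begin{lemma}[{\cite{Dub05,WW13}, \cite[Section~4.2]{Wu17}}]\label{lem::rho}
Fix $\rho>-2$ and set $b(\rho)=(\rho+2)(\rho+6-\kappa)/(4\kappa)$. Let $\gamma$ be an $\SLE_\kappa(\rho)$ in $\HH$ from $u$ to $v$, with force point immediately next to $u$ on one of the two boundary arcs. Let $I$ be the other open arc. Then $\gamma$ avoids $I$, and for every chord $\eta$ with endpoints in $I$,
\[
\E\Big[\one_{\{\gamma\cap\eta=\emptyset\}}\exp\Big(\frac c2\Lambda(\gamma,\eta)\Big)\Big]=r_{U(\eta)}(u,v)^{b(\rho)}.
\]
\end{lemma}

Since $\kappa\le4$, the map $\rho\mapsto b(\rho)$ is a bijection from $(-2,\infty)$ onto $(0,\infty)$, and $b(0)=h$.

The multiple $\SLE_\kappa$ measure on $X_\alpha(x)$ is
\begin{equation}\label{eqn::KL}
\QQ_x(d\gamma)=\one_{\{\gamma\in X_\alpha(x)\}}\exp\Big(\frac c2m(\gamma)\Big)\prod_{j=1}^N(x_{b_j}-x_{a_j})^{-2h}\,\PP_{x_{a_j},x_{b_j}}(d\gamma_j).
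\end{equation}
It is finite and satisfies Definition~\ref{def::restriction} with all exponents equal to $h$ \cite{KL07,Law09}. Its total mass is the pure partition function, and its normalization is the global multiple $\SLE_\kappa$ \cite{PW19}.

\section{Restriction Functional: Commutation and Uniqueness}\label{sec::functional}

In this section $c\le1$. For each $j$, fix $u_j,v_j\in I_j$ such that the counterclockwise arc $(u_jv_j)$ is contained in $I_j$. Let $\E$ be the expectation for independent chords $\eta_j\sim\PP_{u_j,v_j}$. For an admissible set $K$, let $\E^K$ be the expectation for independent chords $\eta_j\sim\PP^{O_j(K)}_{u_j,v_j}$, and set
\[
w(K)=\prod_{j=1}^nr_{O_j(K)}(u_j,v_j)^h\in(0,1].
\]

\subsection{Commutation with SLE}

\begin{lemma}\label{lem::commutation}
Let $\nu$ be an s-finite measure on admissible sets. For every measurable $F\ge0$,
\begin{equation}\label{eqn::commutation}
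\int w(K)\,\E^K[F(\eta)]\,\nu(dK)=\E\Big[\one_{\{\eta_1,\ldots,\eta_n\text{ are disjoint}\}}\,e^{\frac c2m(\eta)}\,Z_\nu(\eta)\,F(\eta)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Fix $K$ and write $O_j=O_j(K)$. The chord $\eta_j$ avoids $K$ if and only if $\eta_j\subset O_j$. In this case, a loop that meets $\eta_j$ leaves $O_j$ if and only if it meets $K$. By Lemma~\ref{lem::perturbation},
\[
w(K)\,\E^K[F(\eta)]=\E\Big[\one_{\{K\cap\eta=\emptyset\}}\exp\Big(\frac c2\sum_{j=1}^n\Lambda(K,\eta_j)\Big)F(\eta)\Big].
\]
On the event $\{K\cap\eta=\emptyset\}$, the chords lie in distinct components of $\HH\setminus K$. Hence they are disjoint, and every loop with $N_\eta\ge2$ meets $K$. Writing $N_\eta=\one_{\{N_\eta\ge1\}}+(N_\eta-1)^+$ and integrating over the loops that meet $K$, we obtain
\[
\sum_{j=1}^n\Lambda(K,\eta_j)=\Lambda(K,\eta)+m(\eta).
\]
Now integrate against $\nu$ and apply Tonelli's theorem.
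\end{proof}

For example, take $n=1$ and suppose $Z_\nu(\eta)=r_{U(\eta)}(u,v)^{b(\rho)}$ for two further boundary points $u,v$. Then the right side of~\eqref{eqn::commutation} is, up to normalization, the law of $\hSLE_\kappa(\rho)$ \cite[Section~3.3]{Wu17}. The lemma represents this law as a mixture of $\SLE_\kappa$ curves in the random domain $O_1(K)$. We now show that the mixing measure can be recovered from the mixture.

\subsection{Deconvolution}

Let $\Sigma=\C\setminus(-\infty,0]$. Denote by $\LS$ the set of univalent maps $f:\Sigma\to\Sigma$ such that
\[
f(\bar z)=\ov{f(z)},\qquad f(1)=1,\qquad f'(1)>0.
\]
This set is closed under composition. For $f\in\LS$, write
\[
f(z)=1+\sum_{k\ge1}t_k(f)(z-1)^k.
\]
The coefficients are real, they determine $f$, and we give $\LS$ the $\sigma$-field that they generate. By the Schwarz--Pick lemma, all $f\in\LS$ map the disc $\{|z-1|\le1/2\}$ into one compact subset of $\Sigma$. By Cauchy's estimate, each $t_k$ is therefore bounded on $\LS$.

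A \textit{monomial} on $\LS^n$ is a function of the form $M(f_1,\ldots,f_n)=\prod_{l=1}^Lt_{k_l}(f_{j_l})$ with $L\ge0$. Its \textit{weight} is $k_1+\cdots+k_L$.

\begin{lemma}\label{lem::deconvolution}
Let $(\xi_1,\ldots,\xi_n)$ be a random element of $\LS^n$, and let $\sigma$ be a finite signed measure on $\LS^n$. Suppose that, for every monomial $M$,
\begin{equation}\label{eqn::convolution}
\int\E\big[M(f_1\circ\xi_1,\ldots,f_n\circ\xi_n)\big]\,\sigma(df)=0.
\end{equation}
Then $\sigma=0$.
\end{lemma}

\begin{proof}
Composing power series, we find
\[
t_k(f\circ\xi)=t_k(f)\,t_1(\xi)^k+\sum_{i<k}t_i(f)\,B_{ik}(\xi),
\]
where $B_{ik}$ is a polynomial in $t_1(\xi),\ldots,t_k(\xi)$. In particular, $B_{ik}$ is bounded. Therefore
\[
\E\big[M(f_1\circ\xi_1,\ldots,f_n\circ\xi_n)\big]=\E\Big[\prod_{l=1}^Lt_1(\xi_{j_l})^{k_l}\Big]\,M(f_1,\ldots,f_n)+R(f_1,\ldots,f_n),
\]
where $R$ is a linear combination of monomials of strictly smaller weight. The coefficient of $M$ is strictly positive, because $t_1>0$ on $\LS$. By~\eqref{eqn::convolution} and induction on the weight, $\int M\,d\sigma=0$ for every monomial $M$.

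The coefficients take values in a countable product of compact intervals. By the Stone--Weierstrass theorem, the image of $\sigma$ in this product vanishes. Hence $\sigma=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm::functional} and Corollary~\ref{cor::filled}}

\begin{proof}[Proof of Theorem~\ref{thm::functional}]
For each $j$, fix a M\"obius automorphism $T_j$ of $\HH$ that sends $(u_jv_j)$ onto $(0,\infty)$. Suppose $D\subset\HH$ is simply connected and agrees with $\HH$ near every point of $(u_jv_j)$. Let $f_{j,D}$ be the conformal map from $\HH$ onto $T_j(D)$ that sends $(0,\infty)$ onto itself and fixes $1$. By Schwarz reflection, $f_{j,D}$ extends to an element of $\LS$, and this element determines $D$. We apply this notation to $D=O_j(K)$ and to $D=D(\eta_j)$.

Let $\tilde\eta_1,\ldots,\tilde\eta_n$ be independent $\SLE_\kappa$ curves in $\HH$ from $0$ to $\infty$. Let $\xi_j\in\LS$ map $\HH$ onto the domain to the right of $\tilde\eta_j$, with $(0,\infty)$ sent onto itself. The law of $(\xi_1,\ldots,\xi_n)$ does not depend on $K$. By conformal invariance of SLE, we may realize $\E^K$ by setting
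\[
\eta_j=T_j^{-1}\circ f_{j,O_j(K)}(\tilde\eta_j).
\]
The map $f_{j,O_j(K)}\circ\xi_j$ sends $\HH$ onto $T_j(D(\eta_j))$, sends $(0,\infty)$ onto itself, and fixes $1$. Hence
\begin{equation}\label{eqn::composition}
f_{j,D(\eta_j)}=f_{j,O_j(K)}\circ\xi_j.
\end{equation}

Let $M$ be a monomial and take $F(\eta)=M(f_{1,D(\eta_1)},\ldots,f_{n,D(\eta_n)})$. This function is bounded. The left side of~\eqref{eqn::commutation} is finite for $F\equiv1$, so~\eqref{eqn::commutation} holds for bounded $F$ of either sign. Its right side is the same for $\nu$ and for $\nu'$.

Let $\sigma$ be the image of $w(K)(\nu-\nu')(dK)$ under $K\mapsto(f_{j,O_j(K)})_{j\le n}$. By~\eqref{eqn::composition}, $\sigma$ satisfies~\eqref{eqn::convolution}, so $\sigma=0$ by Lemma~\ref{lem::deconvolution}. Finally, $w(K)$ is a strictly positive function of $(O_j(K))_{j\le n}$. Dividing by it completes the proof.
\end{proof}

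\begin{proof}[Proof of Corollary~\ref{cor::filled}]
Let $K$ be a filled set. The components of $\HH\setminus K$ are simply connected, because $K\cup\partial\HH$ is connected. If $O_i(K)=O_j(K)$ for some $i\ne j$, there would be a chord from $I_i$ to $I_j$ that avoids $K$ and separates two marked points. This contradicts the connectedness of $K$. Thus $K$ is admissible. Moreover, $K$ is the complement in $\ov\HH$ of $\bigcup_j(O_j(K)\cup I_j)$. The conclusion follows from Theorem~\ref{thm::functional}.
\end{proof}

The formula in Lemma~\ref{lem::rho} is symmetric in $u$ and $v$. Hence Theorem~\ref{thm::functional} also gives a short proof that $\SLE_\kappa(\rho)$ is reversible for $\kappa\le4$ and $\rho>-2$. This result is due to Zhan \cite{Zha08} for $\rho=0$, and to Miller and Sheffield \cite{MS16b} in general. We do not use it below.

\section{Conformal Restriction: One Curve}\label{sec::one}

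Fix real numbers $u<v$. In this section, $\nu$ is an s-finite measure on chords from $u$ to $v$ such that
\begin{equation}\label{eqn::RES_one}
\varphi_*\nu^U=\varphi'(u)^{h_1}\varphi'(v)^{h_2}\,\nu
\end{equation}
for every simply connected $U\subset\HH$ that agrees with $\HH$ near $u$ and $v$, and every conformal bijection $\varphi:U\to\HH$ fixing $u$ and $v$.

Suppose that $0<|\nu|<\infty$. The M\"obius maps fixing $u$ and $v$ satisfy $\varphi'(u)\varphi'(v)=1$, and $\varphi'(u)$ takes every positive value. Comparing total masses in~\eqref{eqn::RES_one} with $U=\HH$ gives $h_1=h_2$. Denoting the common value by $b$, we obtain, for every $U$ as above,
\begin{equation}\label{eqn::mass}
|\nu^U|=r_U(u,v)^b\,|\nu|.
\end{equation}

\begin{proposition}\label{prop::one}
Fix $c\le1$. Suppose that some chord $\gamma_0$ from $u$ to $v$ has a neighborhood $V$ in $\ov\HH$ with $\nu[\gamma\subset V]<\infty$. Then $\nu$ is finite. If $\nu\ne0$, then $h_1=h_2=h$ and $\nu=|\nu|\,\PP_{u,v}$.
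\end{proposition}

\subsection{Proof of Proposition~\ref{prop::one}}

Let $I_1$ and $I_2$ be the two open arcs of $\partial\HH\setminus\{u,v\}$. Every chord from $u$ to $v$ is admissible for the pair $(I_1,I_2)$, and also for each arc separately. In either case $Z_\nu(\eta)=|\nu^{U(\eta)}|$.

\begin{proof}[Proof of Proposition~\ref{prop::one}, Finiteness]
The component $O_j(\gamma_0)$ is a Jordan domain, so its closure is homeomorphic to a closed disc. We may therefore choose a chord in $O_j(\gamma_0)$, with endpoints in $I_j$, such that the domain $G_j$ between this chord and $\gamma_0$ has its closure in $V$. The boundary of $G_j$ contains two subarcs of $I_j$, one ending at $u$ and one ending at $v$. Choose $u_j$ and $v_j$ in the interiors of these two subarcs, labelled as in Section~\ref{sec::functional}.

Let $\mathcal E$ be the event $\{\eta_1\subset G_1,\ \eta_2\subset G_2\}$. It has positive probability by Lemma~\ref{lem::perturbation}. On $\mathcal E$, the two chords are disjoint, and every chord from $u$ to $v$ that avoids them is contained in $V$.

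Apply Lemma~\ref{lem::commutation} with $n=2$ and $F=\one_{\mathcal E}$. Since $w\le1$, the left side of~\eqref{eqn::commutation} is at most $\nu[\gamma\subset V]<\infty$. If $|\nu|=\infty$, then~\eqref{eqn::RES_one} gives $Z_\nu(\eta)=\infty$ on $\mathcal E$, and the right side is infinite. Hence $|\nu|<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::one}, Identification]
Assume $\nu\neq0$ and normalize it so that $|\nu|=1$. Then~\eqref{eqn::mass} holds.

\textit{First}, we show that $b>0$. Lemma~\ref{lem::commutation} with $n=1$ and $F\equiv1$ gives
\[
\E\big[r_{U(\eta)}(u,v)^b\big]=\int w(\gamma)\,\nu(d\gamma)<1.
\]
Since $r_{U(\eta)}\le1$, this forces $b>0$. Thus $b=b(\rho)$ for a unique $\rho>-2$.

\textit{Second}, we identify $\nu$. Send $(u,v)$ to $(0,\infty)$ by a M\"obius map. By~\eqref{eqn::mass} and Lemma~\ref{lem::rho}, the measure $\nu$ and the law of $\SLE_\kappa(\rho)$ with force point $0_-$ have the same restriction functional for the arc $(0,\infty)$. By Theorem~\ref{thm::functional}, the domain adjacent to this arc has the same law in both cases. This domain determines the curve, so $\nu$ is the law of $\SLE_\kappa(\rho)$ with force point $0_-$. The same argument for the arc $(-\infty,0)$ shows that $\nu$ is also the law of $\SLE_\kappa(\rho)$ with force point $0_+$.

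\textit{Finally}, we show that $\rho=0$. In~\eqref{eqn::sde}, the process $V$ is adapted to the filtration of $W$. Thus~\eqref{eqn::sde} is the semimartingale decomposition of $W$ in its own filtration, and this decomposition is determined by the law of $W$. Its finite variation part is $\rho$ times a strictly increasing process when the force point is $0_-$, and $\rho$ times a strictly decreasing process when the force point is $0_+$. Therefore $\rho=0$, so that $b=h$ and $\nu=\PP_{u,v}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop::barrier}}

We use the following result of Sheffield and Werner \cite{SW12}; see \cite{Lup19} for the normalization. Consider a Poisson process of loops in a simply connected proper subdomain of $\C$, with intensity $c/2$ times the Brownian loop measure. If $c>1$, then almost surely any two of its loops are joined by a finite chain of intersecting loops.

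\begin{proof}[Proof of Proposition~\ref{prop::barrier}]
Suppose $0<|\nu|<\infty$ and~\eqref{eqn::RES_one} holds with $c>1$. Then~\eqref{eqn::mass} holds for some $b\in\R$. Send $(u,v)$ to $(0,\infty)$ by a M\"obius map. For $\epsilon\in(0,1/4)$, set
\[
A=\{z\in\ov\HH:|z-3/2|\le\epsilon\},\qquad B=[-3,-1/2]\times[0,\epsilon],\qquad G=\{z\in\HH:1<|z|<2\}.
\]
Let $\mathcal N$ be the event $\{\gamma\cap(A\cup B)=\emptyset\}$, and choose $\epsilon$ so small that $\nu[\mathcal N]>0$.

Sample the Poisson process in $G$, and keep the finitely many loops of diameter at least $\delta$. Let $A_\delta$ be the connected component containing $A$ of the union of $A$ and these loops. Almost surely, some loops of the full process meet $A$ and some meet $B$. By the result above,
\begin{equation}\label{eqn::percolation}
\PP[A_\delta\cap B=\emptyset]\to0\quad\text{as }\delta\to0.
\end{equation}

Fix $\gamma\in\mathcal N$. Define $\hat A$ in the same way as $A_\delta$, but using only the loops that avoid $\gamma$. The set $A_\delta$ avoids $\gamma$ exactly when none of the kept loops that meet $\gamma$ meets $\hat A$, and in that case $A_\delta=\hat A$. The loops that meet $\gamma$ are independent of $\hat A$. So, given $\hat A$, this event has probability at least $\exp(-\frac c2\Lambda(\gamma,\hat A))$. Consequently,
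\[
1\le\E\Big[\one_{\{\gamma\cap A_\delta=\emptyset\}}\exp\Big(\frac c2\Lambda(\gamma,A_\delta)\Big)\Big].
\]

If $\gamma\in\mathcal N$ avoids $A_\delta$, then it separates $A_\delta$ from $B$, so $A_\delta\cap B=\emptyset$. On the event $\{A_\delta\cap B=\emptyset\}$, the set $A_\delta$ avoids the fixed simply connected domain
\[
U_0=\HH\cap\big(\{|z|<1\}\cup\{|z|>2\}\cup\operatorname{int}B\big).
\]
Let $U$ be the component of $\HH\setminus A_\delta$ that contains $U_0$. It is simply connected, and $r_{U_0}\le r_U\le1$. Integrating over $\gamma\in\mathcal N$ and using~\eqref{eqn::mass}, we obtain
\[
\nu[\mathcal N]\le\E\big[\one_{\{A_\delta\cap B=\emptyset\}}|\nu^U|\big]\le|\nu|\,\max\{1,r_{U_0}(0,\infty)^b\}\,\PP[A_\delta\cap B=\emptyset].
\]
This contradicts~\eqref{eqn::percolation}.
\end{proof}

\section{Conformal Restriction: Multiple Curves}\label{sec::multiple}

In this section, $c\le1$ and $(\mu_x)$ satisfies Definition~\ref{def::restriction}. A \textit{tube system} for $x$ is a union $U=U_1\cup\cdots\cup U_N$ of disjoint simply connected subdomains of $\HH$, where $U_j$ agrees with $\HH$ near $x_{a_j}$ and $x_{b_j}$. If $\gamma\in X_\alpha(x)$ and $\gamma\subset U$, then $\gamma_j\subset U_j$ for each $j$. Every $\gamma\in X_\alpha(x)$ is contained in some tube system.

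Definition~\ref{def::restriction} only involves connected domains. We first show that it extends to tube systems, with an unrelated conformal map in each tube.

\subsection{Covariance in Disconnected Domains}

\begin{lemma}\label{lem::disconnected}
Let $U$ and $\tilde U$ be tube systems for $x$ and $\tilde x$. Let $\Phi:U\to\tilde U$ map each $U_j$ conformally onto $\tilde U_j$, with $\Phi(x_i)=\tilde x_i$ for all $i$. Then
\begin{equation}\label{eqn::disconnected}
\Phi_*\mu_x^U=\prod_{i=1}^{2N}\Phi'(x_i)^{h_i}\times\mu_{\tilde x}^{\tilde U}.
\end{equation}
\end{lemma}

\begin{proof}
We begin with an observation. Suppose $U'\subset U$ is open and agrees with $\HH$ near the marked points. By~\eqref{eqn::cocycle},
\begin{equation}\label{eqn::shrink}
\mu_x^{U'}(d\gamma)=\one_{\{\gamma\subset U'\}}\exp\Big(\frac c2\Lambda_U(\gamma,U\setminus U')\Big)\,\mu_x^U(d\gamma).
\end{equation}
This density is conformally invariant, and it is positive and finite on $\{\gamma\subset U'\}$. Hence~\eqref{eqn::disconnected} for $U'$ and $\Phi(U')$ is equivalent to~\eqref{eqn::disconnected} for $U$ and $\Phi(U)$, restricted to the configurations in $\Phi(U')$. By separability, it suffices to prove~\eqref{eqn::disconnected} for a thin tube system around each given configuration $\gamma^0\subset U$.

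\smallbreak
\textit{Step 1: thin tubes.} The chord $\gamma^0_j$ and its reflection in $\R$ form a Jordan curve. Using level lines of the Riemann maps of its two sides, we surround it by an arbitrarily thin closed annulus $Y_j$. This annulus is symmetric about $\R$, has analytic boundary, and meets $\R$ in two intervals, one around each endpoint of $\gamma_j^0$. Put $Y=\bigcup_jY_j$. We take the annuli so thin that:
\begin{itemize}
\item they are disjoint, and $Y\cap\HH\subset U$;
\item $\Phi$ extends by reflection to a univalent map near $Y$;
\item the configurations in $Y$ have finite $\mu_x$-measure, and those in $\Phi(Y)$ have finite $\mu_{\tilde x}$-measure.
\end{itemize}
From now on we replace $U$ by $\HH\cap\operatorname{int}Y$, and $\tilde U$ by its image under $\Phi$.

\smallbreak
\textit{Step 2: connecting the tubes.} The set $Y\cap\R$ consists of $2N$ intervals, and the $2N-1$ gaps between consecutive intervals connect all the annuli. Choose $N-1$ of the gaps which connect the annuli as a tree, and let $S$ be the union of $Y$ and these segments.

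The intervals of $\Phi(Y)\cap\R$ come in the same order as those of $Y\cap\R$. So we can extend $\Phi$ to each chosen segment as an increasing $C^1$ map onto the corresponding gap, in such a way that $\Phi'$ is continuous and nonzero on $S$. The extension is injective on $S$.

By Lemma~\ref{lem::approximation}, there are maps $\Phi_k$, symmetric about $\R$ and univalent near $S$, such that $\Phi_k(x_i)=\tilde x_i$, and $\Phi_k\to\Phi$ and $\Phi_k'\to\Phi'$ uniformly on $S$. Let $\hat U_k$ be the union of $U$ and thin corridors in $\HH$ along the chosen segments, thin enough that $\Phi_k$ is univalent on a symmetric open set containing $\hat U_k$. The domain $\hat U_k$ is simply connected, because the segments form a tree. By symmetry and univalence, $\Phi_k$ takes no real value on $\hat U_k$. Since $\Phi_k'(x_1)>0$ for large $k$, it maps $\hat U_k$ into $\HH$.

Choose a conformal bijection $\psi:\Phi_k(\hat U_k)\to\HH$ that keeps the marked points in increasing order. Applying~\eqref{eqn::RES} to $\psi$ and to $\psi\circ\Phi_k$, we obtain~\eqref{eqn::disconnected} for the map $\Phi_k$ and the connected domain $\hat U_k$. By the observation above, it follows that
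\begin{equation}\label{eqn::approximate}
(\Phi_k)_*\mu_x^U=\prod_{i=1}^{2N}\Phi_k'(x_i)^{h_i}\times\mu_{\tilde x}^{\Phi_k(U)}.
\end{equation}

\smallbreak
\textit{Step 3: the limit.} Let $F$ be a bounded continuous function on $X_\alpha(\tilde x)$ that vanishes unless the configuration lies in a fixed compact set $L\subset\Phi(\operatorname{int}Y)$. For large $k$, the set $L$ lies in $\Phi_k(\operatorname{int}Y)$ and stays at a uniformly positive distance from its boundary. Likewise, the preimages of $L$ in $Y$ lie in a fixed compact subset of $\operatorname{int}Y$. Thus, when we integrate $F$ against~\eqref{eqn::approximate}, both integrals are over fixed events of finite measure, on which the loop terms are uniformly bounded.

On the left side, $F(\Phi_k(\gamma))\to F(\Phi(\gamma))$. On the right side, we claim that, for $\gamma\subset L$,
\[
\Lambda(\gamma,\HH\setminus\Phi_k(U))\to\Lambda(\gamma,\HH\setminus\Phi(U)).
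\]
Indeed, all loops counted here have diameter bounded below. A loop in $\Phi(U)$ eventually lies in $\Phi_k(U)$, and a loop that leaves the closure of $\Phi(U)$ eventually leaves $\Phi_k(U)$. The remaining loops touch the smooth boundary of $\Phi(U)$ without crossing it, and they have measure zero.

By dominated convergence, the two sides of~\eqref{eqn::disconnected} give the same integral to $F$. Such functions determine the measures, so the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm::main}}

\begin{proof}[Proof of Theorem~\ref{thm::main}]
Let $U$ be a tube system for $x$. Choose conformal bijections $\varphi_j:U_j\to\HH$ with $\varphi_j(x_{a_j})=0$ and $\varphi_j(x_{b_j})=1$, and write $\varphi$ for the map equal to $\varphi_j$ on $U_j$. Define
\begin{equation}\label{eqn::nu}
\nu=\prod_{i=1}^{2N}\varphi'(x_i)^{-h_i}\times(\varphi_1,\ldots,\varphi_N)_*\mu_x^U.
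\end{equation}
This is a $\sigma$-finite measure on $N$-tuples of chords from $0$ to $1$ in $\HH$, which are now allowed to intersect. By Lemma~\ref{lem::disconnected}, it does not depend on $x$, $U$ or $\varphi$. It is nonzero, because some $\mu_x$ is nonzero and countably many tube systems cover $X_\alpha(x)$.

\textit{First}, the measure $\nu$ satisfies conformal restriction in each coordinate. Fix $j$, a simply connected domain $D\subset\HH$ that agrees with $\HH$ near $0$ and $1$, and a conformal bijection $\psi:D\to\HH$ fixing $0$ and $1$. In~\eqref{eqn::nu}, replace $U_j$ by $\varphi_j^{-1}(D)$ and $\varphi_j$ by $\psi\circ\varphi_j$. This does not change $\nu$. A loop in $U$ lies in a single tube, so the density in~\eqref{eqn::shrink} depends only on the $j$th chord. It follows that, for any Borel sets $\mathcal B_i$ of chords, $i\ne j$, the s-finite measure
\begin{equation}\label{eqn::marginal}
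\mathcal B\longmapsto\nu[\mathcal B_1\times\cdots\times\mathcal B_{j-1}\times\mathcal B\times\mathcal B_{j+1}\times\cdots\times\mathcal B_N]
\end{equation}
satisfies~\eqref{eqn::RES_one} with exponents $h_{a_j}$ and $h_{b_j}$.

\textit{Second}, the measure $\nu$ is finite. Take a configuration in $U$. It has a neighborhood such that the configurations inside it have finite $\mu_x$-measure and a bounded loop term in~\eqref{eqn::restricted}. Mapping by $\varphi$, we obtain neighborhoods $V_1,\ldots,V_N$ of $N$ chords from $0$ to $1$ such that
\[
\nu[\gamma_1\subset V_1,\ldots,\gamma_N\subset V_N]<\infty.
\]
Applying Proposition~\ref{prop::one} to~\eqref{eqn::marginal} with $j=1$, we may remove the first constraint and keep a finite mass. Repeating this for $j=2,\ldots,N$ gives $|\nu|<\infty$.

\textit{Third}, we identify $\nu$. Each full marginal of $\nu$ is nonzero, so Proposition~\ref{prop::one} gives $h_i=h$ for all $i$. The same proposition shows that every measure of the form~\eqref{eqn::marginal} is a multiple of $\PP_{0,1}$. Using this in one coordinate after another, we find
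\[
\nu[\mathcal B_1\times\cdots\times\mathcal B_N]=C\prod_{j=1}^N\PP_{0,1}[\mathcal B_j],\qquad\text{where }C=|\nu|\in(0,\infty).
\]

\textit{Finally}, we compare with $\QQ_x$. For $\gamma\subset U$, we have
\[
m(\gamma)+\Lambda(\gamma,\HH\setminus U)=\sum_{j=1}^N\Lambda(\gamma_j,\HH\setminus U_j),
\]
since a loop contained in $U$ contributes nothing to either side, and any other loop $\ell$ contributes $N_\gamma(\ell)$ to both. By~\eqref{eqn::KL} and Lemma~\ref{lem::perturbation}, the measure obtained from $\QQ_x$ by the recipe~\eqref{eqn::nu} is therefore $\PP_{0,1}^{\otimes N}$. Thus $\mu_x^U=C\,\QQ_x^U$ for every $x$ and every tube system $U$.

The density in~\eqref{eqn::restricted} is positive and finite on $\{\gamma\subset U\}$, so $\mu_x=C\,\QQ_x$ on this event. Countably many such events cover $X_\alpha(x)$, and the theorem follows.
\end{proof}

\appendix
\section{Appendix: Univalent Approximation}

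We use Mergelyan's theorem in the following form \cite[Chapter~II]{Gam69}. Suppose $S\subset\C$ is compact and $\C\setminus S$ has finitely many components. Then every function that is continuous on $S$ and holomorphic in its interior is a uniform limit on $S$ of rational functions with poles off $S$.

\begin{lemma}\label{lem::approximation}
Let $S$ and $\Phi$ be as in Step~2 of the proof of Lemma~\ref{lem::disconnected}. There are maps $\Phi_k$, each univalent in a neighborhood of $S$, such that $\Phi_k(\bar z)=\ov{\Phi_k(z)}$ and $\Phi_k(x_i)=\Phi(x_i)$ for all $i$, and such that $\Phi_k\to\Phi$ and $\Phi_k'\to\Phi'$ uniformly on $S$.
\end{lemma}

\begin{proof}
Choose rational functions $R_k$ converging to $\Phi'$ uniformly on $S$. The set $\C\setminus S$ has $N$ bounded components, and the first homology of $S$ is generated by the core circles of the annuli. The integral of $\Phi'$ along each core circle vanishes. Hence the sum $s_{k,l}$ of the residues of $R_k$ in the $l$th bounded component tends to $0$ as $k\to\infty$.

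Fix a point $z_l$ in the $l$th bounded component. The function $R_k(z)-\sum_ls_{k,l}/(z-z_l)$ has a single-valued primitive $\Psi_k$ near $S$, which we normalize by $\Psi_k(x_1)=\Phi(x_1)$. Then $\Psi_k\to\Phi$ and $\Psi_k'\to\Phi'$ uniformly on $S$. We define $\Phi_k$ by adding to $\frac12(\Psi_k(z)+\ov{\Psi_k(\bar z)})$ the real polynomial of degree less than $2N$ that makes $\Phi_k(x_i)=\Phi(x_i)$ for all $i$. These polynomials tend to zero, so the convergence is preserved.

It remains to check univalence for large $k$. Suppose that, along a subsequence, $\Phi_k(p_k)=\Phi_k(q_k)$ for distinct points $p_k,q_k\in S$. Since $\Phi$ is injective, we may assume that $p_k$ and $q_k$ converge to the same point $p$. The annuli have smooth boundaries and the segments meet them orthogonally. Hence $p_k$ and $q_k$ are joined in $S$ by a path of length $O(|p_k-q_k|)$. Integrating $\Phi_k'$ along this path gives
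\[
0=\frac{\Phi_k(p_k)-\Phi_k(q_k)}{p_k-q_k}\longrightarrow\Phi'(p)\ne0,
\]
a contradiction. So for large $k$, the map $\Phi_k$ is injective on the compact set $S$ and has no critical point there. It is therefore univalent in a neighborhood of $S$.
\end{proof}

{\small
\begin{thebibliography}{LSW03}

\bibitem[BD16]{BD16}
S.~Benoist and J.~Dub\'edat.
An $\SLE_2$ loop measure.
\textit{Ann. Inst. H. Poincar\'e Probab. Statist.} 52, 2016.

\bibitem[BJ24]{BJ24}
G.~Baverez and A.~Jego.
The CFT of SLE loop measures and the Kontsevich--Suhov conjecture.
Preprint, 2024.

\bibitem[CG25]{CG25}
G.~Cai and Y.~Gao.
Uniqueness of generalized conformal restriction measures and Malliavin--Kontsevich--Suhov measures for $c\in(0,1]$.
Preprint, 2025.

\bibitem[CP14]{CP14}
A.~Chavez and D.~Pickrell.
Werner's measure on self-avoiding loops and welding.
\textit{SIGMA} 10, 2014.

\bibitem[Dub05]{Dub05}
J.~Dub\'edat.
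$\SLE(\kappa,\rho)$ martingales and duality.
\textit{Ann. Probab.} 33, 2005.

\bibitem[Dub07]{Dub07}
J.~Dub\'edat.
Commutation relations for Schramm--Loewner evolutions.
\textit{Comm. Pure Appl. Math.} 60, 2007.

\bibitem[Gam69]{Gam69}
T.~W. Gamelin.
\textit{Uniform Algebras}.
Prentice-Hall, 1969.

\bibitem[KL07]{KL07}
M.~J. Kozdron and G.~F. Lawler.
The configurational measure on mutually avoiding SLE paths.
In \textit{Universality and Renormalization}, Fields Inst. Commun. 50, 2007.

\bibitem[KS07]{KS07}
M.~Kontsevich and Y.~Suhov.
On Malliavin measures, SLE, and CFT.
\textit{Proc. Steklov Inst. Math.} 258, 2007.

\bibitem[Law09]{Law09}
G.~F. Lawler.
Partition functions, loop measure, and versions of SLE.
\textit{J. Stat. Phys.} 134, 2009.

\bibitem[LSW03]{LSW03}
G.~F. Lawler, O.~Schramm, and W.~Werner.
Conformal restriction: the chordal case.
\textit{J. Amer. Math. Soc.} 16, 2003.

\bibitem[Lup19]{Lup19}
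T.~Lupu.
Convergence of the two-dimensional random walk loop-soup clusters to CLE.
\textit{J. Eur. Math. Soc.} 21, 2019.

\bibitem[LW04]{LW04}
G.~F. Lawler and W.~Werner.
The Brownian loop soup.
\textit{Probab. Theory Related Fields} 128, 2004.

\bibitem[MS16a]{MS16a}
J.~Miller and S.~Sheffield.
Imaginary geometry I: interacting SLEs.
\textit{Probab. Theory Related Fields} 164, 2016.

\bibitem[MS16b]{MS16b}
J.~Miller and S.~Sheffield.
Imaginary geometry II: reversibility of $\SLE_\kappa(\rho_1;\rho_2)$ for $\kappa\in(0,4)$.
\textit{Ann. Probab.} 44, 2016.

\bibitem[PW19]{PW19}
E.~Peltola and H.~Wu.
Global and local multiple SLEs for $\kappa\le4$ and connection probabilities for level lines of GFF.
\textit{Comm. Math. Phys.} 366, 2019.

\bibitem[Qia18]{Qia18}
W.~Qian.
Conformal restriction: the trichordal case.
\textit{Probab. Theory Related Fields} 171, 2018.

\bibitem[Qia21]{Qia21}
W.~Qian.
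Generalized disconnection exponents.
\textit{Probab. Theory Related Fields} 179, 2021.

\bibitem[Sch00]{Sch00}
O.~Schramm.
Scaling limits of loop-erased random walks and uniform spanning trees.
\textit{Israel J. Math.} 118, 2000.

\bibitem[SW12]{SW12}
S.~Sheffield and W.~Werner.
Conformal loop ensembles: the Markovian characterization and the loop-soup construction.
\textit{Ann. of Math.} 176, 2012.

\bibitem[Wer08]{Wer08}
W.~Werner.
The conformally invariant measure on self-avoiding loops.
\textit{J. Amer. Math. Soc.} 21, 2008.

\bibitem[Wu15]{Wu15}
H.~Wu.
Conformal restriction: the radial case.
\textit{Stochastic Process. Appl.} 125, 2015.

\bibitem[Wu17]{Wu17}
H.~Wu.
Hypergeometric SLE: conformal Markov characterization and applications.
arXiv:1703.02022, 2017.

\bibitem[WW13]{WW13}
W.~Werner and H.~Wu.
From CLE($\kappa$) to SLE($\kappa,\rho$)'s.
\textit{Electron. J. Probab.} 18, 2013.

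\bibitem[Zha08]{Zha08}
D.~Zhan.
Reversibility of chordal SLE.
\textit{Ann. Probab.} 36, 2008.

\end{thebibliography}
}

\end{document}
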